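\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ff}{\mathfrak f}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{problem}{Problem}
\newtheorem*{problemp}{Problem$'$}
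\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Matrix Fej\'er--Riesz theorem with gaps in several variables:\\ an ADE classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the compact semialgebraic domains, in any dimension, on which finitely many matrix polynomials generate all positive semidefinite matrix polynomials without denominators. In dimension two this happens exactly when the domain is basic and the complex Zariski closure of its boundary has only simple (ADE) singularities. Otherwise finite generation fails already for $2\times2$ matrices. In dimension at least three it always fails. The proof rests on a factorization valid on every basic closed planar set which is the closure of its interior: each positive semidefinite matrix polynomial is a compression of a positive semidefinite matrix divisor of the boundary equation. We also decide when scalar generators suffice for domains with nonsingular boundary, and we settle the problem for all closed convex semialgebraic sets with interior.

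\medskip\noindent
\emph{Keywords:} matrix polynomials, quadratic modules, Nichtnegativstellensatz, simple singularities, matrix factorizations. \emph{MSC:} 14P10, 13J30, 47A56, 13C14.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Positivity of a matrix polynomial on the real line always has an exact algebraic certificate (see e.g.\ \cite{Dj}).

\begin{theorem}[Matrix Fej\'er--Riesz theorem]\label{FR}
If $F\in M_n(\CC[x])$ is positive semidefinite on $\RR$, then $F=P^*P$ for some $P\in M_n(\CC[x])$.
\end{theorem}

Zalar \cite{Za} proved that, once finitely many weights are allowed, such certificates exist on every compact semialgebraic subset of $\RR$. We ask what happens in more variables.

\begin{problem}
Describe, without denominators, the matrix polynomials in several variables which are positive semidefinite on a given semialgebraic set.
\end{problem}

The answer, stated in Subsection \ref{new}, depends on the complex singularities of the boundary. It is governed by the representation theory of curve singularities.

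\subsection{Notation and known results}

Let $X$ be a nonsingular irreducible affine variety over $\RR$ of dimension $d$ with $X(\RR)\ne\emptyset$. The main example is $X=\Aff^d$. Put $A=\RR[X]$ and $B=A\otimes\CC$. Matrices over $B$ carry the involution $F^*=\overline F^{\,T}$.

Let $K\subseteq X(\RR)$ be nonempty, closed and semialgebraic. We call $K$
\begin{itemize}
\item \emph{regular} if it is the closure of its interior;
\item a \emph{domain} if it is a $d$-dimensional topological manifold with boundary (it may be disconnected, and corners and cusps are allowed);
\item \emph{basic} if $K=K_S:=\{g_1\ge0,\dots,g_s\ge0\}$ for a finite set $S=\{g_1,\dots,g_s\}\subset A\setminus\{0\}$.
\end{itemize}
Every domain is regular.

Let $\Pos^n(K)$ be the set of hermitian $n\times n$ matrices over $B$ which are positive semidefinite on $K$. For a finite set $\cG$ of hermitian matrices over $B$, of any sizes, the \emph{$n$-th quadratic module} is
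\[
M^n_\cG:=\Big\{\sum_j P_j^*G_jP_j\colon G_j\in\cG\cup\{1\},\ P_j\text{ a matrix over $B$ with $n$ columns}\Big\},
\]
where the sums are finite. If $\cG$ consists of the scalars $g^e=g_1^{e_1}\cdots g_s^{e_s}$, $e\in\{0,1\}^s$, this is the \emph{$n$-th matrix preordering} $T^n_S$. We call $M^n_\cG$ \emph{saturated} if it equals $\Pos^n(K)$.

\begin{problemp}
For which $K$ is there a finite set $\cG$ such that $M^n_\cG$ is saturated for every $n$? When can $\cG$ be chosen to consist of scalars?
\end{problemp}

The following is known.
\begin{enumerate}
\item For $K\subseteq\RR$ the question on scalar generators is settled by Zalar \cite{Za} and Sun and Zalar \cite{SZ}. The answer is positive for all compact $K$. Jindal and Zalar \cite{JZ} added degree bounds and operator coefficients.
\item For $n=1$, Scheiderer proved that $T^1_S$ is never saturated if $\dim K\ge3$ \cite{S00}, and that it is saturated for many compact sets of dimension two \cite[\S3]{S06}. In particular, $T^1_{\{f\}}$ is saturated if $f\in\RR[x,y]$ is irreducible, its real zeros are nonsingular, and $\{f\ge0\}$ is compact.
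\item Dritschel, Klep, McCullough and Vol\v ci\v c \cite[Theorem 3.1]{DKMV} proved that $T^n_\emptyset$ is saturated for every $n$ if $d=2$ and $K=X(\RR)$ is compact. This is the case of empty boundary, and it is the result closest to ours.
\item Positive \emph{definite} matrix polynomials have certificates in all dimensions under an archimedean hypothesis \cite{SH,KS}.
\end{enumerate}

Suppose that $d=2$ and $K$ is regular. Then $\partial K$ has no isolated points. Its Zariski closure $C\subset X$, the \emph{algebraic boundary}, is therefore empty or a reduced curve, and each component of $C$ meets $\partial K$ in an infinite set. Its ideal $\ff\subseteq A$ is locally principal. \emph{Singularities of $C$ are always taken at all complex points of the affine curve $C$.}

We say that $C$ has \emph{simple normal crossings} at $q$ if it is nonsingular at $q$, or if exactly two components pass through $q$ and they are nonsingular and transversal there. A singularity is \emph{simple} if in suitable formal coordinates over $\CC$ its equation is one of
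\[
A_k\colon y^2+x^{k+1},\quad D_k\colon x(y^2+x^{k-2}),\quad E_6\colon y^3+x^4,\quad E_7\colon y(y^2+x^3),\quad E_8\colon y^3+x^5.
\]
We use two facts about a reduced nonunit $f\in\CC[[x,y]]$; see \cite{GK} and \cite[Chapters 4 and 9]{LW}. Here MCM stands for finitely generated maximal Cohen--Macaulay, which for a reduced curve means torsion-free.
\begin{itemize}
\item[(F1)] If $f$ is simple, then $\CC[[x,y]]/(f)$ has finitely many isomorphism classes of indecomposable MCM modules. For $f=xy$ these are the ring and its quotients by $x$ and by $y$. For $A_2$ they are the ring and its maximal ideal.
\item[(F2)] If $f$ is singular and not simple, then either $f$ has order at least $4$, or $f$ has order $3$ and $f\in(y,x^2)^3$ in suitable coordinates.
\end{itemize}

\subsection{New results}\label{new}

Our first result describes $\Pos^n(K)$ for planar sets, bounded or not, with arbitrary singularities.

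\begin{main}\label{A}
Let $K\subseteq\RR^2$ be regular and basic, and let $\ff=(f)$. Then $F\in\Pos^n(K)$ if and only if $F=P^*GP$ for polynomial matrices $P$ and $G$ such that $G$ is real symmetric, $G\succeq0$ on $K$, and $fG^{-1}$ is a polynomial matrix (see Theorem \ref{structure}).
\end{main}

For $K=\RR^2$ this says that Theorem \ref{FR} holds in two variables if one inserts a positive definite middle factor with constant determinant. Our main theorem decides when finitely many middle factors suffice.

\begin{main}\label{B}
Let $d=2$ and let $K$ be a compact domain. The following are equivalent (see Theorems \ref{suff} and \ref{nec}):
\begin{enumerate}
\item For some finite $\cG$, the module $M^n_\cG$ is saturated for every $n$.
\item For some finite $\cG$, the module $M^2_\cG$ is saturated.
\item $K$ is basic and all singularities of its algebraic boundary are simple.
\end{enumerate}
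The implication $3\Rightarrow1$ holds for all compact regular sets.
\end{main}

Scalar generators are more restrictive.

\begin{main}\label{Cthm}
Let $d=2$ and let $K$ be a compact basic domain such that $C$ has simple normal crossings at the points of $C\cap K$. There is a finite $S\subset A$ with $T^n_S$ saturated for every $n$ if and only if $C$ has simple normal crossings at all its complex points (see Theorem \ref{scalar}).
\end{main}

\begin{main}\label{D}
If $K\subseteq\RR^2$ contains a half-strip, or if $d\ge3$ and $K$ has an interior point, then no finite $\cG$ makes all $M^n_\cG$ saturated (see Theorem \ref{strip} and Proposition \ref{high}).
\end{main}

A half-strip is an image of $[0,\infty)\times[0,1]$ under an affine automorphism. Every unbounded closed convex planar set with interior contains one. So we obtain the following.

\begin{corollary}
Let $K\subseteq\RR^d$, $d\ge2$, be closed, convex and semialgebraic with nonempty interior. A finite $\cG$ with all $M^n_\cG$ saturated exists if and only if $d=2$, the set $K$ is compact and basic, and its algebraic boundary has only simple singularities.
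\end{corollary}

The table collects the answers to Problem$'$ for domains. In the first three rows $d=2$ and $K$ is compact and basic.
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
 & scalars & matrices\\
\hline
simple normal crossings everywhere & Yes & Yes\\
simple singularities, one outside $K$ not a simple normal crossing & No & Yes\\
a singularity which is not simple & No & No\\
\hline
$K$ is not basic & No & No\\
$K\subseteq\RR^2$ contains a half-strip & No & No\\
$d\ge3$ & No & No\\
\hline
\end{tabular}
\end{center}

\begin{remark}
\begin{enumerate}
\item On compact subsets of irreducible curves, saturation for $n=1$ implies saturation for all $n$ \cite[Theorem 4.1]{Za}. This principle fails in the plane, even for domains with smooth boundary (Example \ref{smooth}).
\item We do not classify sets which are not domains, or unbounded domains without a half-strip. We also leave open the question on scalar generators when the singularities of $C$ are simple and all those which are not simple normal crossings lie on $K$.
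\end{enumerate}
\end{remark}

In Sections 2--5 we assume that $d=2$ and that $K$ is regular.

\section{Positive semidefinite matrices are compressions of matrix divisors of the boundary equation}

\subsection{Lattices}

A \emph{hermitian module} is a finitely generated torsion-free $B$-module $L$ with a $B$-valued hermitian form $\la\cdot,\cdot\ra$, conjugate-linear in the first variable, which is nondegenerate on $V_L:=L\otimes\operatorname{Frac}B$. It is a \emph{lattice} if $L$ is projective. It is \emph{positive} if $\la v,v\ra\ge0$ on $K$ for all $v\in L$. In that case the form is positive definite at the general point of $K$, and hence anisotropic.

We write $\la g\ra$ for $B$ with the form $g\bar vw$, and $gL$ for $L$ with its form multiplied by $g$. Put
\[
L^\#:=\{v\in V_L\colon\la v,L\ra\subseteq B\},\qquad D(L):=L^\#/L .
\]
If $L$ is a lattice, then $L^\#$ is projective and $L^{\#\#}=L$. If $L$ is free with Gram matrix $G$, then $D(L)\cong\coker G$.

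For $q\in X(\CC)$ let $\fm\subset A$ be the maximal ideal of functions vanishing at $q$. Let $\cO_q\cong\CC[[x,y]]$ be the completed local ring of $B$ at $q$, and write $D(L)_q=D(L)\otimes_B\cO_q$. A lattice is \emph{elementary} if $\ff D(L)=0$, and \emph{elementary at $q$} if $\ff D(L)_\fm=0$. A free elementary lattice is thus a hermitian matrix factorization of the boundary equation in the sense of Eisenbud \cite{Ei}.

Let $\cG$ be a finite set of matrices which are positive semidefinite on $K$. Let $G$ be the block diagonal sum of $1$ and the members of $\cG$, of size $m$. Then $E_\cG:=B^m/\ker G$ is a positive hermitian module, and by definition
\begin{equation}\label{dict}
F\in M^n_\cG\iff F\text{ is the Gram matrix of $n$ vectors in }E_\cG^N\text{ for some }N.
\end{equation}
If the Gram matrix of a generating set of a positive lattice $L$ lies in $M^n_\cG$, then $L$ embeds isometrically into some $E^N_\cG$. Indeed, by anisotropy, two families with the same Gram matrix satisfy the same linear relations.

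\subsection{The factorization}

\begin{theorem}\label{structure}
Let $K=K_S$. Every $F\in\Pos^n(K)$ is the Gram matrix of $n$ vectors in a positive elementary lattice. This lattice can be taken to be the complexification of a projective $A$-module with a symmetric form.
\end{theorem}

The passage from a form over the function field to a projective module is a classical argument on surfaces \cite{CS}. It was applied to matrix sums of squares in \cite{DKMV}. Here we also have to control the ramification of the form.

\begin{proof}
We have $F=\frac12W^*F_\RR W$, where
\[
F_\RR=\begin{bmatrix}\operatorname{Re}F&-\operatorname{Im}F\\ \operatorname{Im}F&\operatorname{Re}F\end{bmatrix}\in\Pos^{2n}(K),\qquad W=\begin{bmatrix}I\\-iI\end{bmatrix}.
\]
So we may assume that $F$ is real, and work with symmetric forms over $k=\operatorname{Frac}A$.

Over $k$ the matrix $F$ is congruent to a diagonal matrix whose entries lie in $A$ and are nonnegative on $K$. By the Krivine--Stengle Positivstellensatz \cite[Chapter 2]{Ma}, each entry is a sum of terms $g^ec^2$ with $c\in k$. Let $\varphi$ be the diagonal form with the $2^s$ entries $g^e$. For all large $N$, it follows that $F$ is the Gram matrix of vectors $v_1,\dots,v_n$ in the orthogonal sum $V$ of $N$ copies of $\varphi$.

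Let $\fp\subset A$ be a prime of height one, with uniformizer $\pi\in A$ and residue field $k(\fp)$. Write $g^e=u_e\pi^{m_e}$ with units $u_e\in A_\fp$. The second residue $\partial_\fp\varphi$ is the class, in the Witt group of $k(\fp)$, of the diagonal form whose entries are the residues of those $u_e$ for which $m_e$ is odd \cite[Chapter VI]{La}. It vanishes for all but finitely many $\fp$.

\medskip\noindent\textbf{Claim.} If $\fp$ is not the ideal of a component of $C$, then $\partial_\fp\varphi$ is torsion.

\smallskip\noindent\emph{Proof of Claim.} Suppose it is not. By Pfister's local-global principle \cite[Chapter VIII]{La}, it has nonzero signature at some ordering of $k(\fp)$. By the Artin--Lang theorem, there are then infinitely many real points $p$ of the curve $V(\fp)$ with
\[
\sum_{m_e\text{ odd}}\sgn u_e(p)\ne0 .
\]
Choose such a $p\notin C$ at which all $u_e$ are units and $d\pi\ne0$. Near $p$, the signature of $\varphi$ takes different values on the sides $\pi>0$ and $\pi<0$. But where no $g_j$ vanishes, this signature is $\prod_j(1+\sgn g_j)$. It equals $2^s$ on $K$ and $0$ off $K$. Hence $p\in\partial K\subseteq C$, a contradiction. This proves the Claim.

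\medskip
Choose $N$ so that $\partial_\fp V=0$ for all $\fp$ as in the Claim. Call a submodule of $V$ \emph{integral} if the form takes values in the base ring on it. Adding suitable multiples of a basis of $V$ to the $v_i$, we obtain a finitely generated integral $A$-module which spans $V$. All integral modules containing it lie in its dual, which is noetherian. Let $L$ be a maximal one.

The module $\bigcap_\fp L_\fp$, taken over all primes of height one, is integral. So it equals $L$, and $L$ is reflexive. Since $A$ is regular of dimension two, $L$ is projective. Each $L_\fp$ is a maximal integral $A_\fp$-module: if $L_\fp+A_\fp v$ is integral, then so is $L+Atv$ for a suitable $t\notin\fp$.

Take an orthogonal basis $e_i$ of $L_\fp$ with $\la e_i,e_i\ra=u_i\pi^{m_i}$, where the $u_i$ are units. Maximality gives $m_i\in\{0,1\}$. It also shows that the diagonal form over $k(\fp)$ with the entries $u_i$, $m_i=1$, is anisotropic. Indeed, an isotropic vector $(c_i)$ would allow us to adjoin $\pi^{-1}\sum c_ie_i$.

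This anisotropic form represents $\partial_\fp V$. So all $m_i$ vanish unless $\fp$ belongs to a component of $C$. Thus $\ff L^\#\subseteq L_\fp$ for every $\fp$, and $\ff L^\#\subseteq L$. Finally, $L$ is positive because $\varphi$ is positive definite on a dense subset of $K$.
\end{proof}

Projective modules over $\RR[x,y]$ are free \cite{Se}, so Theorem \ref{A} follows.

\begin{remark}
Apply Theorem \ref{A} to $F=\diag(g_1,\dots,g_s)$. We see that every regular basic set $K\subseteq\RR^2$ has the form $\{G\succeq0\}$, where each irreducible factor of $\det G$ divides the boundary equation.
\end{remark}

\section{Compact sets with simple boundary singularities have saturated quadratic modules}

This section proves the implication $3\Rightarrow1$ of Theorem \ref{B}.

\begin{theorem}\label{suff}
Let $K=K_S$ be compact, and suppose that all singularities of $C$ are simple. Then there is a finite $\cG$ such that $M^n_\cG$ is saturated for every $n$.
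\end{theorem}

The proof has three ingredients:
\begin{enumerate}
\item Theorem \ref{structure}, which reduces the problem to elementary lattices.
\item Proposition \ref{coker}, which produces a certificate from purely local data on cokernels.
\item The finiteness statement (F1).
\end{enumerate}

\subsection{From cokernels to certificates}

\begin{proposition}\label{coker}
Let $K=K_S$ be compact, and let $L$ and $E$ be positive lattices. Suppose that for each $q\in X(\CC)$ the module $D(L)_q$ is a direct summand of a power of $D(E)_q$. Then $L$ embeds isometrically into a finite orthogonal sum of lattices of the form $g^eE$ and $\la g^e\ra$.
\end{proposition}

The hypothesis ignores the forms on the cokernels. In Step 2 we apply a scalar Positivstellensatz in the commutative algebra generated by one self-adjoint element, a device taken from \cite{KS}.

\begin{proof}
Replace $E$ by $E\perp\la1\ra$. By a \emph{morphism} $L\to E$ we mean a $B$-linear map $L^\#\to E^\#$ which sends $L$ into $E$. The adjoint of a morphism $L\to E$ is a morphism $E\to L$, because $L^{\#\#}=L$ and $E^{\#\#}=E$.

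\medskip\noindent\textbf{Step 1.} \emph{There are morphisms $\phi\colon L\to E^N$ and $\theta\colon E^N\to L$ with $\theta\phi=1$.}

The morphisms $L\to E$ form the kernel of $\Hom_B(L^\#,E^\#)\to\Hom_B(L,D(E))$. So their formation commutes with the flat base change $B\to\cO_q$. Let $\mathfrak a$ be the $B$-module spanned by all composites $L\to E\to L$ of morphisms. We have to show that $1\in\mathfrak a$, and it suffices to check this after tensoring with each $\cO_q$.

Over $\cO_q$ the inclusion $L\subseteq L^\#$ is a free resolution of $D(L)_q$. Hence it is the direct sum of the minimal resolution and of copies of the identity map of $\cO_q$. By hypothesis, the minimal resolution is a direct summand of a power of the inclusion $E\subseteq E^\#$ over $\cO_q$. The same holds for the identity map of $\cO_q$, because of the summand $\la1\ra$. Thus $1\in\mathfrak a\otimes\cO_q$.

\medskip\noindent\textbf{Step 2.} \emph{Correcting $\phi$ to an isometry.}

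Consider the self-adjoint endomorphism
\[
h:=\theta^*\theta+(1-\phi\theta)^*(1-\phi\theta)
\]
of $E^N$. It satisfies $\phi^*h\phi=1$.

For $p$ in a dense subset of $K$, the fibres of $L$ and $E^N$ at $p$ are Hilbert spaces. In such a fibre, the identity $v=\phi\theta v+(1-\phi\theta)v$ gives
\[
\|v\|^2\le\big(1+\tr(\phi^*\phi)(p)\big)\,\la v,h(p)v\ra .
\]
The function $\tr(\phi^*\phi)\in B$ is bounded on $K$. So the eigenvalues of these $h(p)$ are real and at least $c$, for a constant $c>0$. It follows that the characteristic polynomial $\chi(t)$ of $h$ lies in $A[t]$. By continuity, its roots are at least $c$ at every point of $K$.

The set $\{(p,t)\in K\times\RR\colon\chi(p,t)=0\}$ is compact, and $t>0$ on it. Schm\"udgen's theorem \cite{Sm} says that a polynomial which is positive on a compact basic set lies in the preordering generated by the defining inequalities. Therefore
\[
t\equiv\sum_j g^{e_j}r_j(t)^2\pmod\chi,\qquad r_j\in A[t],\quad e_j\in\{0,1\}^s .
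\]
By the Cayley--Hamilton theorem, $h=\sum_jg^{e_j}r_j(h)^2$. For $v,w\in L$ we get
\[
\la v,w\ra=\la\phi v,h\phi w\ra=\sum_jg^{e_j}\la r_j(h)\phi v,\,r_j(h)\phi w\ra .
\]
So $v\mapsto(r_j(h)\phi v)_j$ is the required embedding.
\end{proof}

\subsection{Choosing the generators}

If $L$ is elementary, then $D(L)_q$ has projective dimension at most one over $\cO_q$ and is killed by $\ff$. So it is zero or an MCM module over $\cO_q/\ff\cO_q$. In particular, the support of $D(L)$ is a union of components of $C$. At a nonsingular point $q$ of $C$, the module $D(L)_q$ is free over $\cO_q/\ff\cO_q$.

\begin{proof}[Proof of Theorem \ref{suff}]
The curve $C$ has finitely many components and finitely many singular points. At each singular point there are finitely many indecomposable MCM modules, by (F1). Taking a finite orthogonal sum, we obtain a positive elementary lattice $E$ such that, for every positive elementary lattice $L$:
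\begin{enumerate}
\item the support of $D(L)$ is contained in that of $D(E)$;
\item at each singular point $q$, every indecomposable summand of $D(L)_q$ is a summand of $D(E)_q$.
\end{enumerate}
Then $L$ and $E$ satisfy the hypothesis of Proposition \ref{coker}. Let $G$ be the Gram matrix of a generating set of $E$, and put
\[
\cG:=\{g^e,\ g^eG\colon e\in\{0,1\}^s\}.
\]
Theorem \ref{structure} and Proposition \ref{coker} give $\Pos^n(K)\subseteq M^n_\cG$. The reverse inclusion is clear.
\end{proof}

\section{Domains without a saturated $M^2_\cG$ for any finite set $\cG$}

The implication $1\Rightarrow2$ of Theorem \ref{B} is trivial. The remaining one is the following.

\begin{theorem}\label{nec}
Let $K$ be a compact domain. If $M^2_\cG$ is saturated for a finite $\cG$, then $K$ is basic and all singularities of $C$ are simple.
\end{theorem}

We need two lemmas. The first is a converse to Proposition \ref{coker} for elementary lattices.

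\begin{lemma}\label{split}
Let $E$ be a positive hermitian module, and let $L\subseteq E$ be a lattice, with the restricted form, which is elementary at $q$. Then $D(L)_q$ is a direct summand of $D(E)_q$.
\end{lemma}

\begin{proof}
Let $P\colon V_E\to V_L$ be the orthogonal projection. It suffices to show that $Pw\in L_\fm$ for all $w\in E$, since then $L_\fm$ is an orthogonal summand of $E_\fm$. As $L$ is projective over $A$, it is enough to prove that $Pw\in L_\fp$ for all primes $\fp\subset\fm$ of height one.

Note that $Pw\in L^\#$. If $\ff\not\subseteq\fp$, then $L^\#_\fp=L_\fp$ and we are done.

Otherwise $V(\fp)$ is a component of $C$. Its function field is real, so $B_\fp$ is a discrete valuation ring with a uniformizer in $A$. Choose an orthogonal basis $e_i$ of $L_\fp$. Since $L$ is elementary at $q$, each $d_i=\la e_i,e_i\ra$ has order $0$ or $1$ along $\fp$. Write $Pw=\sum c_ie_i$. On a dense subset of $K$ we have
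\[
0\le|c_i|^2d_i\le\la w,w\ra .
\]
If $c_i$ had a pole along $\fp$, then so would $|c_i|^2d_i$. This function would be unbounded on $K$ near a general point of the infinite set $V(\fp)\cap\partial K$. But $\la w,w\ra\in A$ is locally bounded. Hence all $c_i$ lie in $B_\fp$.
\end{proof}

\begin{lemma}\label{sign}
Let $K$ be a compact basic domain, let $\ff'$ be the ideal of a union of components of $C$, and let $q\in X(\CC)$. There is $f\in\ff'$ which is nonnegative on $K$ and generates $\ff'$ at $q$ and at every point of $K$.
\end{lemma}

\begin{proof}
Write $K=K_S$, and let $C_i$ be a component of $C$. Near a general point of $C_i\cap\partial K$, exactly one side of $C_i$ lies in $K$. So some $g_j$ vanishes to odd order along $C_i$. This $g_j$ changes sign at all but finitely many real points of $C_i$. Hence $C$ meets the interior of $K$ in a finite set.

Since $K$ is a surface with boundary, each $p\in K$ therefore has arbitrarily small neighbourhoods $U_p$ in $K$ such that $U_p\setminus C$ is connected and dense in $U_p$. So we can choose $U_p$ and $f_p\in\ff'$ such that $f_p$ generates $\ff'$ at the points of $U_p$ and $f_p\ge0$ on $U_p$. On $U_p\cap U_{p'}$ the unit $f_p/f_{p'}$ is positive.

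Take a finite subcover and a continuous partition of unity $(\tau_p)$ subordinate to it. Approximate each $\tau_p$ uniformly on $K$ by some $u_p\in A$. If the approximation is close enough, then $f=\sum u_pf_p$ is, near each point of $K$, a positive unit times one of the nonnegative local generators. This property survives the addition of a small multiple of an element generating $\ff'$ at $q$. So we can also arrange that $f$ generates $\ff'$ at $q$.
\end{proof}

The main step is the construction of explicit families of $2\times2$ matrices. The division into two cases, and the use of the ideal of entries in the second, follow Buchweitz, Greuel and Schreyer \cite{BGS}. The additional difficulty here is that the matrices must be positive semidefinite on all of $K$.

\begin{proposition}\label{family}
Let $K$ be compact, and let $q$ be a singular point of $C$ which is not simple. Suppose that $f\in\ff$ is nonnegative on $K$ and generates $\ff$ at $q$. Then there are infinitely many $H\in\Pos^2(K)$ such that $\det H$ generates $\ff A_\fm$ and the modules $(\coker H)_q$ are pairwise nonisomorphic.
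\end{proposition}

\begin{proof}
The point $q$ may be real or nonreal. We treat the two cases of (F2).

\medskip\noindent\textbf{Case 1:} \emph{$f$ has order at least $4$ at $q$.}

Choose $x,y\in A$ which generate $\fm A_\fm$, and put $\ell=x+iy$. Then $\ell$ and $\bar\ell$ are coordinates in $\cO_q$, and $f\in(\ell,\bar\ell)^4B_\fm$. Averaging a corresponding expression for $f$ with its conjugate, we can write
\[
f=\psi\ell^4+\bar\psi\bar\ell^4+c_0\ell\bar\ell,\qquad\psi\in B_\fm,\quad c_0\in\fm^2A_\fm .
\]
For real $\lambda>0$ define
\[
H_\lambda:=\begin{bmatrix}
\ell\bar\ell&\lambda\ell^2-\lambda^{-1}\bar\psi\bar\ell^2\\[2pt]
\lambda\bar\ell^2-\lambda^{-1}\psi\ell^2&c_0+(\lambda^2+\lambda^{-2}\psi\bar\psi)\ell\bar\ell
\end{bmatrix}.
\]
Expanding gives $\det H_\lambda=f$. For a suitable $t\in A\setminus\fm$, the hermitian matrix $t^2H_\lambda$ has entries in $B$. Its determinant is nonnegative on $K$, and its first entry is positive on a dense subset of $K$. Hence $t^2H_\lambda\in\Pos^2(K)$.

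Suppose that $H_\lambda$ and $H_\mu$ have isomorphic cokernels over $\cO_q$. Their entries have order at least two, so both are minimal presentations. Therefore $H_\mu=PH_\lambda Q$ with $P,Q\in GL_2(\cO_q)$. Taking determinants gives $\det P\det Q=1$.

Let $Z_\lambda\in M_2(\CC)$ be the coefficient of $\ell\bar\ell$ in $H_\lambda$. Then $Z_\mu=P(q)Z_\lambda Q(q)$, so $\det Z_\mu=\det Z_\lambda$. On the other hand,
\[
\det Z_\lambda=\kappa+\lambda^2+\lambda^{-2}(\psi\bar\psi)(q),
\]
where $\kappa$ is the coefficient of $\ell\bar\ell$ in $c_0$. This function of $\lambda$ takes infinitely many values.

\medskip\noindent\textbf{Case 2:} \emph{$f$ has order $3$ and lies in $(y,x^2)^3$.}

The ideal $(y,x^2)$ depends only on the triple tangent line $y=0$, and this line is real if $q$ is real. So we may take $x,y\in A$, generating $\fm A_\fm$. Write
\[
f=\varepsilon y^3+\alpha x^2y^2+\beta x^4y+\gamma x^6,\qquad\varepsilon,\alpha,\beta,\gamma\in A_\fm ,
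\]
where $\varepsilon$ is a unit. If $q$ is real, change the sign of $y$ if necessary so that $\varepsilon(q)>0$. Let $\rho\in\fm^2$ be the sum of the squares of a set of generators of $\fm$. It is positive on $X(\RR)\setminus\{q\}$.

Fix a large real $\lambda$. If $q$ is real, then $f<0$ at all real points near $q$, other than $q$, where $y\le-\lambda x^2$. So $y+\lambda x^2>0$ on $K\setminus\{q\}$ near $q$. Whether or not $q$ is real, compactness now gives a constant $\Lambda$ such that
\[
a:=y+\lambda x^2+\Lambda\rho^2>0\quad\text{on }K\setminus\{q\}.
\]

The ring $A_\fm/(a)$ is a discrete valuation ring with uniformizer $x$. In it, $y\equiv-\lambda x^2$ modulo $x^4$. Hence $f\equiv-\delta x^6\pmod a$ for some $\delta\in A_\fm$ with
\[
\delta(q)=(\varepsilon\lambda^3-\alpha\lambda^2+\beta\lambda-\gamma)(q).
\]
As $\lambda$ is large, this value is nonzero, and it is positive if $q$ is real. Dividing by $\delta$ and clearing denominators, we get
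\[
uf+t^2x^6=ac,\qquad u,t\in A\setminus\fm,\quad c\in A,
\]
where $u(q)>0$ if $q$ is real. The identity is preserved if we replace $(u,c)$ by $(u+\Lambda'a,\,c+\Lambda'f)$. Taking $\Lambda'$ large, we may assume that $u>0$ on $K$. Then
\[
H_\lambda:=\begin{bmatrix}a&tx^3\\tx^3&c\end{bmatrix}
\]
has determinant $uf$ and belongs to $\Pos^2(K)$.

Give $x$ and $y$ the weights $1$ and $2$ in $\cO_q$. Then $a$ has weighted order $2$ and $ac$ has weighted order at least $6$. So $c$ has weighted order at least $4$. Modulo terms of weight at least $3$, the ideal generated by the entries of $H_\lambda$ is therefore the line $\CC(y+\lambda x^2)$. This ideal is a Fitting ideal of $(\coker H_\lambda)_q$. So the cokernel determines $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nec}]
Saturation of $M^2_\cG$ implies saturation of $M^1_\cG$. So the members of $\cG$ are positive semidefinite on $K$. For each real point $p\notin K$ there is a polynomial which is nonnegative on $K$ and negative at $p$. Hence some member of $\cG$ is not positive semidefinite at $p$. Thus $K$ is defined by the principal minors of the members of $\cG$, and $K$ is basic.

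Suppose that $C$ has a singular point $q$ which is not simple. By Lemma \ref{sign}, Proposition \ref{family} applies. Each matrix $H$ which it provides defines a positive lattice that is elementary at $q$. By \eqref{dict}, this lattice embeds into some $E^N_\cG$. By Lemma \ref{split}, the module $(\coker H)_q$ is a summand of $D(E_\cG)_q^N$.

The Krull--Schmidt theorem holds over the complete local ring $\cO_q$. Since $(\coker H)_q$ has two generators, it is a sum of at most two of the finitely many indecomposable summands of $D(E_\cG)_q$. This leaves finitely many isomorphism classes, contradicting Proposition \ref{family}.
\end{proof}

\begin{remark}
The assumption that $K$ is a domain was used only to find $f$. So Theorem \ref{B} also holds for every compact regular $K\subset\RR^2$ on which the boundary equation does not change sign.
\end{remark}

\section{Saturated preorderings with scalar generators}

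Theorem \ref{Cthm} follows from the next result.

\begin{theorem}\label{scalar}
Let $K$ be a compact basic domain.
\begin{enumerate}
\item If $C$ has simple normal crossings everywhere, then there is a finite $S$ such that $T^n_S$ is saturated for every $n$.
\item If such an $S$ exists, then $C$ has simple normal crossings at every $q\in C(\CC)\setminus K$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{scalar}.1]
Start with any $S$ such that $K=K_S$. By Lemma \ref{sign} and quasi-compactness of the Zariski topology, we can enlarge $S$ by finitely many functions which are nonnegative on $K$, so that the ideal of each component of $C$ is generated at each point by a member of $S$.

Let $E$ be the orthogonal sum of all $\la g^e\ra$. By (F1), at each $q\in C(\CC)$ every indecomposable MCM module over $\cO_q/\ff\cO_q$ is a summand of $D(E)_q$. Now apply Theorem \ref{structure} and Proposition \ref{coker}.
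\end{proof}

For a disc, or a convex polygon with its usual description, no enlargement of $S$ is needed.

\begin{proof}[Proof of Theorem \ref{scalar}.2]
Let $q\notin K$ be a singular point of $C$, and choose $f\in\ff$ as in Lemma \ref{sign}.

\medskip\noindent\textbf{Claim.} There is a positive lattice $L$, elementary at $q$, such that $\fm\cO_q/(f)$ is a summand of $D(L)_q$.

\smallskip\noindent\emph{Proof of Claim.} Choose a surjection $P_0=A^r\to\fm/\ff$. Its kernel $P_1$ is projective, since $\fm/\ff$ has depth one at each closed point of its support. Let $^\vee$ denote the $A$-dual, and put
\[
Q_1:=P_1\oplus P_0^\vee\ \subseteq\ Q_0:=P_0\oplus P_1^\vee .
\]
Then $\ff Q_0\subseteq Q_1$. The hyperbolic symmetric form $\beta_0$ gives a perfect pairing $Q_1\times Q_0\to A$. Let $\lambda_j$ be generators of $Q_0^\vee$ and $\mu_j$ generators of $Q_1^\vee$. The symmetric form
\[
\beta_1:=\sum_j\lambda_j^2+f\sum_j\mu_j^2
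\]
also maps $Q_1\times Q_0$ into $A$.

Let $p\in K$. At $p$ the module $\fm/\ff$ is isomorphic to $A/(f)$. So locally at $p$ the module $Q_1$ has a basis $(e_i)_{i\in I\sqcup J}$ such that the vectors $e_i$, $i\in I$, and $f^{-1}e_i$, $i\in J$, form a basis of $Q_0$. In the corresponding coordinates put
\[
\omega(v):=\sum_{i\in I}v_i^2+f\sum_{i\in J}v_i^2 .
\]
The entry $\beta_0(e_i,e_j)$ is divisible by $f$ whenever $i$ or $j$ lies in $J$. Hence $|\beta_0(v,v)|\le c\,\omega(v)$ on $K$ near $p$, for a constant $c$. Locally, the coordinates $v_i$ with $i\in I$ are combinations of the $\lambda_j$, and all $v_i$ are combinations of the $\mu_j$. Hence also $\omega(v)\le c'\beta_1(v,v)$ on $K$ near $p$.

Let $\rho$ be the sum of the squares of a set of generators of $\fm$. It is positive on $K$. By compactness, $\beta=\beta_0+\Lambda\rho\beta_1$ is positive semidefinite on $K$ for large $\Lambda$. As a pairing $Q_1\times Q_0\to A$ it is congruent to $\beta_0$ modulo $\fm$, so it is perfect at $\fm$. The complexification $L$ of $(Q_1,\beta)$ therefore satisfies $D(L)_q\cong(Q_0/Q_1)\otimes_A\cO_q$. This proves the Claim.

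\medskip
By saturation, $L$ embeds into an orthogonal sum of lattices $\la g^e\ra$. By Lemma \ref{split} and Krull--Schmidt, $\fm\cO_q/(f)$ is a direct sum of modules $\cO_q/(g^e)$. Since $q$ is singular, this module needs exactly two generators. So
\[
\fm\cO_q/(f)\cong\cO_q/(g)\oplus\cO_q/(g'),\qquad g,g'\in\fm\subset A .
\]

Write $f=xf_1+yf_2$ in local coordinates. The left side is presented by the matrix $\left[\begin{smallmatrix}y&f_1\\-x&f_2\end{smallmatrix}\right]$. Comparing Fitting ideals gives $(gg')=(f)$ and $(g,g')=\fm\cO_q$. By faithful flatness, the corresponding equalities hold in $A_\fm$. So exactly two components of $C$ pass through $q$. They are given locally by $g$ and $g'$, and they are nonsingular and transversal at $q$.
\end{proof}

\begin{example}
Let $f=x^3(1-x)-y^2$ and $K=\{f\ge0\}\subset\RR^2$. The only singularity of $C$ is a cusp of type $A_2$ at the origin. The matrix
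\[
G=\begin{bmatrix}x&y\\y&x^2(1-x)\end{bmatrix}\in\Pos^2(K)
\]
has determinant $f$. Its cokernel at the origin has rank one and is not cyclic. By (F1), it is the nonfree indecomposable MCM module. Theorem \ref{structure} and Proposition \ref{coker} show that $M^n_{\{f,G,fG\}}$ is saturated for every $n$. By Lemma \ref{split}, the matrix $G$ lies in no $T^2_S$ with $K_S=K$.
\end{example}

\begin{example}\label{smooth}
For $m\in\{2,4\}$ let
\[
f_m=(1+x^2)^m(1-x^2)-y^m,\qquad K_m=\{f_m\ge0\}.
\]
The polynomial $f_m$ is irreducible by Eisenstein's criterion, and $K_m$ is a compact domain. The only singular points of its algebraic boundary are $(\pm i,0)$. So $T^1_{\{f_m\}}$ is saturated by \cite{S06}.

For $m=2$ these points are nodes of an irreducible curve. Finitely many matrix generators saturate all sizes, but no finite set of scalar generators does. For $m=4$ they are quadruple points, and $M^2_\cG$ is not saturated for any finite $\cG$.
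\end{example}

\section{Unbounded sets and higher dimensions}

It remains to prove Theorem \ref{D}. In the plane the obstruction comes from nontrivial positive definite forms with constant determinant. Such forms were discovered by Parimala \cite{Pa}, and were studied by means of vector bundles in \cite{KOP}.

\begin{theorem}\label{strip}
If a closed semialgebraic set $K\subseteq\RR^2$ contains a half-strip, then no finite $\cG$ makes all $M^n_\cG$ saturated.
\end{theorem}

\begin{proof}
We may assume that $K\supseteq[0,\infty)\times[0,1]$. Let $Y=\PP^1\times\Aff^1$ over $\CC$, with coordinates $(x,y)$. Let $\cO_\infty$ be the local ring of the divisor $x=\infty$.

Let $E$ be a positive hermitian module. Choose an orthogonal basis $e_i$ of $V_E$ such that each $d_i=\la e_i,e_i\ra$ has degree $0$ or $-1$ in $x$. In a sum $\sum|c_i|^2d_i$ the leading coefficients in $x$ are nonnegative for $y\in[0,1]$, so they cannot cancel. Hence
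\[
\{v\in V_E\colon\la v,v\ra\in\cO_\infty\}=\bigoplus_i\cO_\infty e_i .
\]
This module and the localizations of $E$ in codimension one define a reflexive sheaf $\overline E$ on $Y$. It is a vector bundle, because $Y$ is a nonsingular surface. The construction takes orthogonal sums to direct sums.

The function
\[
j_E(c):=\dim H^0\big(\PP^1,\overline E|_{y=c}(-1)\big),\qquad c\in\CC,
\]
is upper semicontinuous. Let $J(E)$ be the finite set on which it exceeds its generic value. Then $J(E\perp E')=J(E)\cup J(E')$.

Apply Theorem \ref{structure} to the whole plane and to the Motzkin polynomial $x^4y^2+x^2y^4-3x^2y^2+1$, which is nonnegative but not a sum of squares. We obtain a lattice $L=L^\#$, positive on $\RR^2$, with a vector $v$ such that $\la v,v\ra$ is the Motzkin polynomial.

\medskip\noindent\textbf{Claim.} $J(L)\ne\emptyset$.

\smallskip\noindent\emph{Proof of Claim.} For $L$ the functions $d_i$ are nonnegative on $\RR^2$ wherever they are defined. So their degree in $x$ is even, and hence zero. Thus the form is perfect on $\overline L$, and all restrictions $\overline L|_{y=c}$ have degree zero.

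Let $c$ be real, and let $w$ be a section of $\overline L|_{y=c}$ which vanishes at $\infty$. Then $\la w,w\ra$ is a regular function on $\PP^1$ with a zero. So it vanishes identically, and $w=0$ by definiteness at the real points. The generic value of $j_L$ is therefore $0$.

If $J(L)$ were empty, then all $\overline L|_{y=c}$ would be trivial. By cohomology and base change, $\overline L$ would be pulled back from $\Aff^1$, and hence trivial. The Gram matrix of a global basis would be regular on $Y$, so its entries would lie in $\CC[y]$. By Theorem \ref{FR}, the Motzkin polynomial would be a sum of squares. This contradiction proves the Claim.

\medskip
Suppose that all $M^n_\cG$ are saturated. For $t\in\RR$ let $L_t$ be the pullback of $L$ under $y\mapsto y+t$. By \eqref{dict}, it embeds into some $E^N_\cG$. It is an orthogonal summand there, because $L_t=L_t^\#$. Hence
\[
J(L)-t=J(L_t)\subseteq J(E_\cG)\qquad\text{for all }t\in\RR .
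\]
This is impossible, since $J(L)$ is nonempty and $J(E_\cG)$ is finite.
\end{proof}

In higher dimensions, Scheiderer's argument for scalar generators \cite{S00} carries over to matrix generators.

\begin{proposition}\label{high}
If $d\ge3$ and $K$ has an interior point, then $M^1_\cG$ is not saturated for any finite $\cG$.
\end{proposition}

\begin{proof}
Suppose that it is saturated. The block diagonal sum $G$ of $1$ and the members of $\cG$ is then positive semidefinite on $K$. Choose an interior point $p$ of $K$ at which the rank of $G$ is maximal. Near $p$ the rank is constant, so Cholesky factorization gives $G=U^*U$ with $U$ real analytic. Hence every element of $M^1_\cG$ is a sum of squares of real power series at $p$.

Let $x_1,x_2,x_3\in A$ be part of a system of local coordinates centred at $p$. The Motzkin form
\[
x_1^4x_2^2+x_1^2x_2^4+x_3^6-3x_1^2x_2^2x_3^2
\]
is nonnegative, so it lies in $M^1_\cG$. Comparing terms of lowest degree shows that it is a sum of squares of cubic forms. This is false \cite[Chapter 1]{Ma}.
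\end{proof}

\end{document}
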